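# Mean first passage times have convergent increments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider first passage percolation and the continuous-time frog model on $\mathbb Z^d$, $d\ge2$. We show that the time constant $\mu$ is continuously differentiable, and that $\mathbb E T(0,x+z)-\mathbb E T(0,x)-\nabla\mu(x)\cdot z\to0$ as $|x|\to\infty$. In particular, $n\mapsto\mathbb E T(0,ne_1)$ is eventually increasing, which settles the large-distance form of a 1965 conjecture of Hammersley and Welsh for a wide class of edge weights. No assumption is made on the limit shape. The proof combines cuts of the environment along hyperplanes with a rigidity estimate for optimal paths. We also deduce a local form of the shape theorem.

## 1. Introduction

The frog model and first passage percolation (FPP) describe an infection spreading on $\mathbb Z^d$. In the first, infected particles perform random walks and infect the resting particles that they meet. In the second, the infection crosses each edge in a random time. In both, the infection time of a site is a minimum over paths.

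FPP was introduced by Hammersley and Welsh [HW]; see [ADH] for a survey. Shape theorems for the frog model were proved in [AMP, RS], and deviation bounds in [K]. Can and Nakajima [CN] showed that its passage time has sublinear variance. Such results describe the passage time up to an error which grows with the distance. They do not compare the mean infection times of two neighbouring sites, which is our subject.

We now define the models through the time $t(u,v)$ of a step from $u$ to $v$.

In the *frog model*, $(S^u)_{u\in\mathbb Z^d}$ are independent rate-one continuous-time simple random walks with $S^u_0=u$, and $t(u,v)=\inf\{s\ge0:S^u_s=v\}$.

In *FPP*, the edges carry i.i.d. weights $\tau_e\ge0$ with law $F$. We put $t(u,v)=\tau_{\{u,v\}}$ for neighbours and $t(u,v)=\infty$ otherwise. We always assume the following.

- **(F1)** $F$ is *useful*: with $t_0=\min\operatorname{supp}F$, we have $F(\{t_0\})<p_c$ if $t_0=0$ and $F(\{t_0\})<\vec p_c$ if $t_0>0$. Here $p_c$ and $\vec p_c$ are the thresholds of bond and oriented bond percolation.
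- **(F2)** $\mathbb E\exp(\tau_e^a)<\infty$ for some $a>0$.
- **(F3)** For some $\eta>0$, $F$ and its translate by $\eta$ are not mutually singular.

Every law with a density satisfies (F1) and (F3), and every law with at least two atoms satisfies (F3).

In both models, set
$$T(x,y)=\inf\Big\{\sum_{i=1}^k t(v_{i-1},v_i):v_0=x,\ v_k=y\Big\},\qquad m(x)=\mathbb E T(0,x).$$
The function $m$ is subadditive. The time constant $\mu(x)=\lim_k m(kx)/k$ extends to a norm on $\mathbb R^d$, whose unit ball is the limit shape.

Hammersley and Welsh conjectured that mean passage times increase with the distance along an axis. Van den Berg [vdB] gave a counterexample at distance two for times restricted to a cylinder, so the natural question concerns large distances. Our main result answers it and identifies the increments. We write $|\cdot|$ for the $\ell^1$ norm.

**Theorem 1.1.** *Let $d\ge2$. In both models the following hold.*

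*(i) There are $c,C>0$ such that for all $x,z\in\mathbb Z^d$ with $x\neq0$ and $|z|=1$,*
$$\big|m(x+z)-m(x)-\big(\mu(x+z)-\mu(x)\big)\big|\le C\exp\big(-c(\log|x|)^{1/7}\big).$$

*(ii) The norm $\mu$ is continuously differentiable on $\mathbb R^d\setminus\{0\}$.*

*Consequently, $m(x+z)-m(x)-\nabla\mu(x)\cdot z\to0$ as $|x|\to\infty$, for each $z\in\mathbb Z^d$. In particular, for each $x\ne0$,*
$$\lim_{n\to\infty}\big[\mathbb E T(0,(n+1)x)-\mathbb E T(0,nx)\big]=\mu(x)>0 .$$

Monotonicity was known for certain restricted passage times (Alm and Wierman [AW]) and for sufficiently concentrated weights (Gouéré [G]). At large distances it was known for Euclidean FPP (Howard [H]) and for essentially one-dimensional graphs (Ahlberg [Ah]). To our knowledge, convergence of the increments on $\mathbb Z^d$ was open even for exponential weights.

Part (ii) was recently proved for planar FPP with Gamma weights [O], and its analogue for the planar corner growth model in [JRS]. Earlier, Bakhtin and Dow [BD] proved differentiability in continuum models by shearing the environment. Theorem 1.1 does not cover the discrete-time frog model of [CN], for which we lack an analogue of Lemma 2.3.

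### 1.1. Sketch of the proof

Cut the environment along a hyperplane between $0$ and $x$, and translate the far side by $z$. This preserves the law of the environment. Hence the change $\Delta$ in the passage time has mean $m(x+z)-m(x)$, wherever the cut is made. A comparison of this kind, using one layer of the lattice, appears in [G].

Suppose that a typical cut changes the optimal path only near the cut. We can then make $M$ well-separated cuts and combine the local changes, which gives
$$m(x+Mz)-m(x)\le M\big(m(x+z)-m(x)+o(1)\big).$$
For $M\approx|x|^{9/10}$ we may replace $m$ by $\mu$ on the left. Using both $z$ and $-z$, convexity gives the theorem.

The main task is therefore to show that a nearly optimal path must meet a given short portion of the optimal path. We split off one fair bit from the time of a step, and condition on the optimal path and on everything except the bits along it. These bits are then uniform on a set defined by upper bounds on their sums over intervals. Two observations apply.

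- (O1) If the partial sums of the bits fluctuate much on an interval, the constraints covering that interval are rarely tight.
- (O2) If the constraints of one scale are rarely tight without a longer one being tight, the partial sums fluctuate much at that scale.

The probabilities in (O2) telescope, so over $q$ scales they are of order $1/q$ on average. Fluctuations at different scales are orthogonal, so together they have size at least of order $q^{3/2}$. This beats the factor $\log|x|$ lost in (O1), and the gain can be iterated.

The exchange of two samples used for (O1) is in the spirit of cluster swapping [Sh]. For (O2) we use an exchangeable pair in the sense of Stein [St]. In the plane, related control of nearby geodesics was obtained in [DEP] by other means.

### 1.2. A local form of the shape theorem

The shape theorem controls $T(0,x+y)-T(0,x)$ only when $|y|$ is comparable to $|x|$. Theorem 1.1 removes this restriction.

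**Proposition 1.2.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that for all $x,y\in\mathbb Z^d$,*
$$\mathbb E\big|T(0,x+y)-T(0,x)-\big(\mu(x+y)-\mu(x)\big)\big|\le\varepsilon|y|+C_\varepsilon .$$

### 1.3. Notation

- ${\rm B}(n)=[-n,n]^d\cap\mathbb Z^d$. A *walk* is a finite sequence of sites, and a *path* is a walk with distinct sites.
- The *carrier* of a step $(u,v)$ is the edge $\{u,v\}$ in FPP and the frog at $u$ in the frog model. The steps of a path have distinct carriers.
- The environment is an i.i.d. field $\omega=(\omega_y)_{y\in\mathbb Z^d}$. Here $\omega_y$ contains the weights of the edges $\{y,y+e_i\}$, or the walk $S^y-y$, together with any auxiliary variables. Thus $t(u,v)$ is determined by $v-u$, $\omega_u$ and $\omega_v$.
- The constants $c,C>0$ depend only on the model and may vary. The parameter $n$ is large, and $\Lambda=(\log n)^{C_0}$ for a large constant $C_0$.
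- An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$.

### 1.4. Organization of this paper

Section 2 collects deviation estimates, the construction of the bits and a discrete convexity inequality. Theorem 1.1 is proved in Section 3 and Proposition 1.2 in Section 4.

## 2. Preliminaries

### 2.1. Deviation estimates on first passage times

**Lemma 2.1.** *For all $x\in\mathbb Z^d\setminus\{0\}$ and $k\ge1$:*

*(a) $\mathbb P(T(0,x)\ge s)\le Ce^{-s^c}$ for $s\ge C|x|$;*

*(b) $\mathbb P(\text{some path from }0\text{ with }k\text{ steps has time less than }ck)\le Ce^{-ck}$;*

*(c) $\mathbb P(t(0,x)=T(0,x))\le Ce^{-|x|^c}$.*

*Moreover, $\mu$ is a norm, and a.s. only finitely many paths from $0$ have time below any given bound.*

*Proof.* In FPP, (a) follows from (F2) by using one fixed path, (b) is [Ke, Proposition 5.8], and (c) is trivial. The last assertions follow from (b).

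Consider the frog model. Its jump chains form a discrete-time frog model, for which (a) is [K, Proposition 2.4]; see also [CN, Lemma 2.1]. Given the jump chains, an optimal discrete-time path using $k$ jumps takes a continuous time distributed as a sum of $k$ independent standard exponentials. This proves (a).

For (c) we argue as in [CN]. The event forces $T(0,x)\ge|x|^{3/2}$ or $t(0,x)\le|x|^{3/2}$. Apply (a) to the first case and the Gaussian bound for the walk to the second.

Finally, summing over jump times gives $\sum_{y\ne0}\mathbb E e^{|y|-9t(0,y)}\le\sum_{j\ge1}(e/10)^j\le\frac12$. By independence,
$$\sum_{(v_0=0,\dots,v_k)\text{ path}}\mathbb E\exp\Big(|v_k|-9\sum_i t(v_{i-1},v_i)\Big)\le2^{-k}.$$
Markov's inequality gives (b), the finiteness statement and $\mu(x)\ge c|x|$. ∎

To break ties, give each ordered pair $(u,v)$ an independent uniform variable $\zeta(u,v)\in(0,1)$. The *cost* of a path is the pair $(\sum t,\sum\zeta)$, ordered lexicographically. Let $\gamma_{u,v}$ be the a.s. unique path of least cost from $u$ to $v$. Its subpaths also have least cost.

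We call $\omega$ *regular* if, for all $u\in{\rm B}(n^2)$ and $v\in\mathbb Z^d$:

- **(R1)** $T(u,v)\le C|u-v|+\Lambda$;
- **(R2)** every path from $u$ with $k\ge\Lambda$ steps has time at least $ck$;
- **(R3)** $t(u,v)=T(u,v)$ implies $|u-v|\le\Lambda$.

By Lemma 2.1, $\omega$ is regular w.o.p. if $C_0$ is large. For regular $\omega$, $u\in{\rm B}(n^{3/2})$ and $|u-v|\le n^{3/2}$,
$$\gamma_{u,v}\text{ has at most }C(|u-v|+\Lambda)\text{ steps, each of length at most }\Lambda.\tag{2.1}$$

For FPP with an exponential moment, stronger forms of the next lemma are classical [Ta, Al]. We give a proof covering both models. Part (ii) follows the convex hull method of [Al]; see also [Te].

**Lemma 2.2.** *(i) Uniformly in $0<|x|\le n^{3/2}$, we have $|T(0,x)-m(x)|\le\Lambda^3|x|^{1/2}$ w.o.p.*

*(ii) For all $x\in\mathbb Z^d$, $0\le m(x)-\mu(x)\le C|x|^{4/5}$.*

*Proof.* (i) Talagrand's convex distance inequality [Ta, Theorem 4.1.1] has the following consequence on a product space. Suppose that for each $\omega\in\mathcal A$ there is a nonempty set $S$ of coordinates such that every $\omega'\in\mathcal A'$ differs from $\omega$ in at least $u\sqrt{|S|}$ coordinates of $S$. Then $\mathbb P(\mathcal A)\mathbb P(\mathcal A')\le e^{-u^2/4}$.

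Let $\omega,\omega'$ be regular, and let $S$ be the vertex set of $\gamma_{0,x}(\omega)$, so that $|S|\le C\Lambda|x|$. Each step affected by passing to $\omega'$ can be replaced by a path of time at most $C\Lambda$. Writing $T=T(0,x)$, we get
$$T(\omega')\le T(\omega)+C\Lambda\,\#\{y\in S:\omega_y\ne\omega'_y\}.$$
Hence
$$\mathbb P(\text{regular},\,T\le a)\,\mathbb P(\text{regular},\,T\ge a+s)\le\exp\big(-cs^2/(\Lambda^3|x|)\big).$$
Take $s=\Lambda^3|x|^{1/2}/3$, and let $a$ or $a+s$ be a median of $T$. Then $T$ is within $s$ of its median w.o.p. Since $\mathbb E T^2\le C|x|^2$, the mean is within $s+1$ of the median.

(ii) The lower bound is subadditivity. For large $r$, define
$$\mu_r(x)=\min\Big\{\sum_{0<|y|\le r}\lambda_y m(y):\lambda_y\ge0,\ \sum_y\lambda_yy=x\Big\}.$$
This function is subadditive and positively homogeneous, and it decreases to $\mu$ on $\mathbb Z^d$ as $r\to\infty$. Some minimizer has at most $d$ nonzero coefficients. Rounding them down gives
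$$m(x)\le\mu_r(x)+Cr.\tag{2.2}$$

Let $r<|x|\le r^2$ and $n=r^2$. With positive probability, $\omega$ is regular and the bound in (i) holds for all pairs in ${\rm B}(n^2)$ at distance at most $n$. Cut $\gamma_{0,x}$ into at most $C\Lambda|x|/r$ pieces of at most $r/\Lambda$ steps, with displacements $y_i$. Then
$$\mu_r(x)\le\sum_i m(y_i)\le m(x)+\Lambda^3|x|^{1/2}+C\Lambda^4|x|r^{-1/2}\le(1+r^{-1/4})\,m(x).$$
The resulting bound is trivial for $|x|\le r$. Therefore $\mu_r\le(1+r^{-1/4})\mu_{r^2}$. Iterating, $\mu_r\le(1+Cr^{-1/4})\mu$ on $\mathbb Z^d$. Now take $r=|x|^{4/5}$ in (2.2). ∎

We call $\omega$ *typical* if it is regular and

- **(R4)** $|T(u,v)-\mu(v-u)|\le2\Lambda^3|u-v|^{4/5}$ for all $u\in{\rm B}(n^2)$ and $|u-v|\le n^{3/2}$.

By Lemma 2.2, $\omega$ is typical w.o.p.

### 2.2. Bits along optimal paths

For a carrier $e$, let $\tau_e$ be its weight in FPP and its first holding time in the frog model. In the second case $F$ denotes the exponential law, and we take $\eta=\Lambda^{-3d}$. In both models, $\tau_e$ is a summand in the time of every step carried by $e$.

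Let $F_a$ be the translate of $F$ by $a$. Put $\theta=\frac12(F\wedge F_{-\eta})$, which is nonzero, and let $\theta_\eta$ be its translate by $\eta$. Then $F-\theta-\theta_\eta\ge0$. We may therefore write
$$\tau_e=b_e+\eta X_e$$
as follows, independently for each $e$. With probability $2\theta(\mathbb R)$ the carrier is *active*; then $b_e$ has law proportional to $\theta$, and $X_e\in\{0,1\}$ is an independent fair bit. Otherwise $X_e=0$, and $b_e$ has law proportional to $F-\theta-\theta_\eta$.

Given all weights or trajectories, and $\zeta$, the bits are independent. The conditional probability that $X_e=1$ is $g(\tau_e)$, where $g=d\theta_\eta/dF$.

**Lemma 2.3.** *There is $\delta>0$, independent of $n$, such that for $|x|=n$ the following holds w.o.p. Among any $k\ge\Lambda^2$ consecutive steps of $\gamma_{0,x}$, at least $\delta k$ have bit $1$.*

*Proof.* By a binomial tail bound, it suffices to find w.o.p., in each such stretch, $ck$ carriers with $g(\tau_e)\ge c$.

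In FPP we use Jacquet's theorem [J], with a pattern consisting of one edge. It states that if $F$ is useful and $F(E)>0$, then with probability at least $1-Ce^{-c|u-v|}$ every optimal path from $u$ to $v$ has at least $c|u-v|$ edges with weight in $E$. Take $E=\{g\ge c\}$ with $c$ small. By (R1) and (R2), the ends of a stretch of $k$ steps are at distance at least $ck$. A union bound over the ends concludes.

In the frog model, $g=\frac12\mathbf 1_{[\eta,\infty)}$. There are at most $(2\Lambda+1)^{dk}$ paths from a given site with $k$ steps of length at most $\Lambda$. On each, at least half of the frogs have $\tau_e<\eta$ with probability at most $2^k\eta^{k/2}$. The product of these bounds is at most $2^{-k}$, and we conclude using (2.1). ∎

### 2.3. A discrete Prékopa–Leindler inequality

The following is due to Klartag and Lehec [KL] for $l=1$ and extends to all $l$ by induction; see also [HKS]. Rounding is coordinatewise.

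**Lemma 2.4.** *Let $f_1,f_2,f_3,f_4:\mathbb Z^l\to[0,\infty)$ be finitely supported. Suppose that for all $a,b\in\mathbb Z^l$,*
$$f_1(a)f_2(b)\le f_3\big(\lfloor\tfrac{a+b}2\rfloor\big)\,f_4\big(\lceil\tfrac{a+b}2\rceil\big).$$
*Then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.*

## 3. Proof of Theorem 1.1

Throughout this section, $|x|=n$, $\gamma_{0,x}=(v_0,\dots,v_l)$, and
$$\varepsilon_n=\exp\big(-(\log n)^{1/7}\big).$$

### 3.1. Two propositions and the proof of Theorem 1.1

**Proposition 3.1.** *Let $|z|=1$ and $M=\lceil n^{9/10}\rceil$. For large $n$,*
$$m(x+Mz)-m(x)\le M\big(m(x+z)-m(x)+\varepsilon_n^{\,c}\big).$$

Its proof uses the following rigidity estimate. Given an integer $L$ with $kL\le l$, the $k$-th *block* of $\gamma_{0,x}$ is $\{v_i:(k-1)L\le i\le kL\}$. It is *$u$-rigid* if it is visited by every walk from $0$ to $x$ of time at most $T(0,x)+u$.

**Proposition 3.2.** *There is an integer $L=L(n)$ with $\exp((\log n)^{2/3})\le L\le n^{o(1)}$ such that, for large $n$ and all $k\ge1$ and $u\ge1$,*
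$$\mathbb P(kL\le l\text{ and the }k\text{-th block is not }u\text{-rigid})\le u\,\varepsilon_n .$$

*Proof of Theorem 1.1 assuming Proposition 3.1.* By Lemma 2.2(ii) and Proposition 3.1,
$$\frac{\mu(x+Mz)-\mu(x)}M\le m(x+z)-m(x)+C\varepsilon_n^{\,c}.\tag{3.1}$$
By convexity, the left side is at least $\mu(x+z)-\mu(x)$. This is one half of (i). Applying (3.1) to $(x+z,-z)$ gives the other half.

Fix $\xi\ne0$, and let $\partial_z\mu(\xi)$ be the one-sided directional derivative. Take $x$ within distance $d$ of $a\xi$, with $a$ large. By convexity and homogeneity, the left side of (3.1) is at least $\partial_z\mu(\xi)-C/M$. Add the corresponding inequality for $(x+z,-z)$ and let $a\to\infty$. We obtain
$$\partial_z\mu(\xi)+\partial_{-z}\mu(\xi)\le0.$$
The reverse inequality holds by convexity, so all partial derivatives of $\mu$ exist away from $0$. A convex function with this property is continuously differentiable there. ∎

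### 3.2. Proof of Proposition 3.1

Choose a linear functional $h$ with $h\le\mu$ and $h(x)=\mu(x)$. Then $|h(y)|\le C|y|$. We consider levels $s$ in $\mathcal I=[\mu(x)/3,2\mu(x)/3)$.

#### 3.2.1. Most levels are crossed quickly

For a path $(y_i)$, let $N_s^w$ be the number of indices $i$ with $|h(y_i)-s|\le w$. We say that $s$ is *$(w,a)$-clean* for the path if any two such indices differ by less than $2a$.

**Lemma 3.3.** *Let $\omega$ be typical, $w\ge1$ and $\Lambda w\le a\le n$. For each of the paths $\gamma_{0,x}$ and $\gamma_{0,x+z}$,*
$$\int N_s^w\,\mathbf 1\{s\text{ is not }(w,a)\text{-clean}\}\,ds\le Cw\Lambda^4na^{-1/5}.$$

*Proof.* Call $i$ *slow* if $|h(y_i)-h(y_j)|\le2w$ for some $j$ with $|i-j|\ge a$. At a level which is not clean, every index counted by $N^w_s$ is slow. So the integral is at most $2wV$, where $V$ is the number of slow indices.

By the Vitali covering lemma, there are disjoint intervals $[i,j]$ of total length at least $V/4$, each with $j-i\ge a$ and $|h(y_j-y_i)|\le2w$. The excess
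$$e(i,j)=T(y_i,y_j)-h(y_j-y_i)$$
is additive along the path. By (R2), it is at least $c(j-i)$ on each chosen interval.

On a complementary interval with $k$ steps, the excess is at least $-2\Lambda^4k^{4/5}$, by (R4), (2.1) and $h\le\mu$. There are at most $Cn/a$ such intervals, with at most $Cn$ steps in all. By Hölder's inequality, their total excess is at least $-C\Lambda^4na^{-1/5}$. The excess of the whole path is at most $C\Lambda^3n^{4/5}$. Hence $V\le C\Lambda^4na^{-1/5}$. ∎

#### 3.2.2. One cut

Let $\tilde\omega$ be an independent copy of $\omega$. The *cut* of $\omega$ at level $s$ is
$$\omega^s_y=\begin{cases}\omega_y&\text{if }h(y)<s,\\ \omega_{y-z}&\text{if }h(y)\ge s\text{ and }h(y-z)\ge s,\\ \tilde\omega_y&\text{otherwise.}\end{cases}$$
It has the law of $\omega$. We mark its passage times with a superscript $s$. Then $\Delta_s=T^s(0,x+z)-T(0,x)$ satisfies
$$\mathbb E\Delta_s=m(x+z)-m(x).\tag{3.2}$$

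Write $\gamma=\gamma_{0,x}(\omega)$ and $\gamma'=\gamma_{0,x+z}(\omega^s)$. The *band* of $s$ is $\{y:|h(y)-s|\le\Lambda^2\}$. Let $N_s$ and $N_s'$ be the numbers of vertices of $\gamma$ and $\gamma'$ in the band.

Suppose that $\omega$ and $\omega^s$ are typical. By (2.1), neither path can jump over the band. Move the vertices of $\gamma$ by $y\mapsto y+z\mathbf 1\{h(y)\ge s\}$. A step starting outside the band becomes a step with the same time in $\omega^s$. Replace the image of each other step by the optimal path between its ends. By (R1) and (2.1), this *repair* takes time at most $\Lambda^2$ and has diameter at most $C\Lambda^2$.

In the same way, move $\gamma'$ by $y\mapsto y-z\mathbf 1\{h(y)\ge s\}$ and repair it in $\omega$. This gives a walk $\Gamma$ from $0$ to $x$. We obtain
$$-\Lambda^2N'_s\le\Delta_s\le\Lambda^2N_s,\qquad \text{time}(\Gamma)\le T(0,x)+\Lambda^2(N_s+N_s').\tag{3.3}$$

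Put $A=\lceil\varepsilon_n^{-1/4}\rceil$, which eventually exceeds every fixed power of $\Lambda$. Let $i_0$ be the first index at which $\gamma$ is in the band, and let $k=\lceil i_0/L\rceil$. We call $s$ *good* if:

- **(G1)** $s$ is $(\Lambda^2,A)$-clean for $\gamma$ and for $\gamma'$;
- **(G2)** $s$ is $(A^2,L)$-clean for $\gamma$;
- **(G3)** the blocks $k-4$ and $k+4$ of $\gamma$ are $A^2$-rigid.

These blocks exist, since $i_0$ and $l-i_0$ are at least $cn/\Lambda$. A level which is not good is *bad*.

**Lemma 3.4.** *Suppose that $\omega,\omega^s$ are typical and $s$ is good. Then there are indices $a<b\le a+9L$ such that all visits of $\gamma$ to the band occur strictly between $a$ and $b$, and*
$$T^s(v_a,v_b+z)\le T(v_a,v_b)+\Delta_s .$$

*Proof.* By (G1) and (3.3), the time of $\Gamma$ is at most $T(0,x)+A^2$. By (G3), $\Gamma$ visits some $v_a$ in block $k-4$ and some $v_b$ in block $k+4$. Both indices are at distance at least $3L$ from $i_0$. By (G2), they enclose all visits to the band, and
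$$h(v_a)<s-A^2,\qquad h(v_b)>s+A^2.$$

By (G1), the part of $\gamma'$ between its first and last visits to the band has fewer than $2A$ steps. Its image in $\Gamma$, and all repairs, therefore lie in $\{|h-s|\le A^2\}$. Hence $v_a$ lies on $\gamma'$ before its first visit to the band, and $v_b+z$ lies on $\gamma'$ after its last visit.

The parts of $\gamma'$ before $v_a$ and after $v_b+z$ are transferred to $\omega$ without repair. Thus $T^s(0,v_a)\ge T(0,v_a)$ and $T^s(v_b+z,x+z)\ge T(v_b,x)$. It follows that
$$T^s(v_a,v_b+z)\le T^s(0,x+z)-T(0,v_a)-T(v_b,x)=T(v_a,v_b)+\Delta_s.\qquad∎$$

Let $\mathrm{err}_s=\Lambda^2(N_s+N_s')$ if $\omega,\omega^s$ are typical and $s$ is bad, and let $\mathrm{err}_s=0$ otherwise. We claim that
$$\int_{\mathcal I}\mathbb E[\mathrm{err}_s]\,ds\le Cn\Lambda^8A^{-1/50}.\tag{3.4}$$

All expectations in the proof of this claim are restricted to typical environments. For fixed $s$, the pair $(\omega^s,\gamma')$ has the law of $(\omega,\gamma_{0,x+z})$. So Lemma 3.3 bounds the expected measure of the levels violating (G1) or (G2) by
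$$Cn\big(\Lambda^6A^{-1/5}+A^2\Lambda^4L^{-1/5}\big).$$
There are at most $Cn/L$ blocks, and each value of $k$ corresponds to a set of levels of measure at most $C\Lambda^2L$. By Proposition 3.2, (G3) contributes at most $Cn\Lambda^2A^2\varepsilon_n$. The bad levels thus have expected measure at most $Cn\Lambda^6A^{-1/5}$.

Now put $A_0=\lceil A^{1/10}\rceil$. We have $N_s\le2A_0$ unless $s$ is not $(\Lambda^2,A_0)$-clean for $\gamma$, and likewise for $N'_s$. By Lemma 3.3 again, the left side of (3.4) is at most $Cn\Lambda^8(A_0A^{-1/5}+A_0^{-1/5})$. This proves the claim.

#### 3.2.3. Many cuts

Let $R=\mu(x)/(3M)$, which is of order $n^{1/10}$. By (3.4) and averaging, there are deterministic levels $s_i=s_1+(i-1)R\in\mathcal I$, $1\le i\le M$, such that
$$\sum_{i=1}^M\mathbb E[\mathrm{err}_{s_i}]\le CM\Lambda^8A^{-1/50}.\tag{3.5}$$

Obtain $\omega^*$ by cutting successively at $s_M,s_{M-1},\dots,s_1$. These cuts use disjoint parts of $\tilde\omega$, so $\omega^*$ has the law of $\omega$. With $s_0=-\infty$ and $s_{M+1}=\infty$, we have for $1\le i\le M$
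$$\omega^*_{y+(i-1)z}=\omega^{s_i}_y\qquad\text{whenever }s_{i-1}+C\le h(y)\le s_{i+1}-C.\tag{3.6}$$

Suppose that $\omega$, $\omega^*$ and all $\omega^{s_i}$ are typical, which holds w.o.p. We transfer $\gamma$ to $\omega^*$ using
$$\varphi(y)=y+\#\{i:s_i\le h(y)\}\,z .$$

For each good level $s_i$, take $a,b$ from Lemma 3.4. By (2.1), the part of $\gamma$ from $v_a$ to $v_b$ and the path $\gamma_{v_a,v_b+z}(\omega^{s_i})$ lie in $\{|h-s_i|\le C\Lambda^2L\}$. Since $C\Lambda^2L<R/4$, these parts of $\gamma$ are disjoint for different $i$, and (3.6) gives
$$T^*(\varphi(v_a),\varphi(v_b))\le T(v_a,v_b)+\Delta_{s_i}.$$

Every remaining step either keeps its time, by (3.6), or starts in the band of a bad level. In the second case we repair it in time at most $\Lambda^2$. Using the lower bound in (3.3) at the bad levels,
$$T^*(0,x+Mz)-T(0,x)\le\sum_{s_i\text{ good}}\Delta_{s_i}+\sum_{s_i\text{ bad}}\Lambda^2N_{s_i}\le\sum_{i=1}^M(\Delta_{s_i}+\mathrm{err}_{s_i}).$$

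Take expectations. By Lemma 2.1(a) and the Cauchy–Schwarz inequality, the atypical environments contribute $o(1)$. Proposition 3.1 now follows from (3.2) and (3.5). ∎

### 3.3. Proof of Proposition 3.2

#### 3.3.1. Conditioning on the optimal path

Fix a deterministic path $\gamma=(v_0,\dots,v_l)$ from $0$ to $x$. Let $X=(X_1,\dots,X_l)$ be the bits of its steps, and write $X(I)=\sum_{i\in I}X_i$. Let $\mathcal F_\gamma$ be generated by all the other variables, including the $b_e$ and the set of active carriers.

Let $K=K_\gamma$ be the $\mathcal F_\gamma$-measurable set of values of $X$, vanishing at inactive steps, for which $\gamma_{0,x}=\gamma$. Given $\mathcal F_\gamma$ and $\{\gamma_{0,x}=\gamma\}$, the vector $X$ has the uniform law $\nu$ on $K$.

A *detour* is a path from $v_i$ to $v_j$, $i<j$, which has no other vertex on $\gamma$ and is not a step of $\gamma$. The path $\gamma$ has least cost if and only if every detour costs more than the part of $\gamma$ that it replaces. Necessity is clear. For sufficiency, split a competing path at its visits to $\gamma$. Each piece costs at least the signed increment of the cost along $\gamma$ between its ends, with equality only for the steps of $\gamma$.

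The time of a detour minus the time of the replaced part has the form $\beta-\eta X(I)$, where $\beta$ is $\mathcal F_\gamma$-measurable. In FPP, $I=\{i+1,\dots,j\}$. In the frog model the bit of $v_i$ cancels, and $I=\{i+2,\dots,j\}$. So each detour imposes a condition $X(I)\le D$, for an integer $D$ with $\eta D\le\beta$. An inactive step imposes $X_i\le0$. Therefore, when $K$ is nonempty,
$$K=\{X\in\{0,1\}^l:X(I)\le D_I\text{ for all intervals }I\subset\{1,\dots,l\}\},\tag{3.7}$$
where $D_I\in\{0,1,\dots,\infty\}$ is the smallest bound imposed on $I$. In particular, lowering bits preserves $K$.

For an interval $J$, define the *gap*
$$G_J(X)=\min_{I\supset J}\big(D_I-X(I)\big).$$
Take $J=\{(k-1)L+1,\dots,kL\}$. A walk from $0$ to $x$ avoiding the $k$-th block contains, after erasing loops, a detour whose interval contains $J$. On $\{\gamma_{0,x}=\gamma\}$, its time is at least $T(0,x)+\eta G_J$. Hence
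$$\eta G_J>u\quad\Longrightarrow\quad\text{the }k\text{-th block is }u\text{-rigid}.\tag{3.8}$$

Let $K_{\le j}$ and $K_{>j}$ be the projections of $K$ on the coordinates $\le j$ and $>j$. Set
$$Q=\frac1{|K|}\sum_{j=0}^l|K_{\le j}|\,|K_{>j}|,\qquad \ell_0=\lceil\Lambda^2\rceil.$$
We claim that, with probability $1-O(n^{-2})$, the set $K$ associated with $\gamma_{0,x}$ satisfies
$$l\le n^2,\qquad Q\le n^{2d+2},\qquad \nu\big(X(I)\ge\delta|I|\text{ for all intervals with }|I|\ge\ell_0\big)\ge\tfrac12.\tag{3.9}$$

The first and third conditions follow from (2.1), Lemma 2.3 and Markov's inequality.

For the second, suppose that $X\in K_{\le j}\times K_{>j}$. Then $(X_{\le j},0)\in K$, so $(v_0,\dots,v_j)$ has least cost in the corresponding environment. Raising the later bits does not change its cost and cannot help a competitor. Thus $(v_0,\dots,v_j)=\gamma_{0,v_j}$ in the actual environment. Similarly, $(v_j,\dots,v_l)=\gamma_{v_j,x}$. The pair $(\gamma,j)$ is therefore determined by the site $v_j$. Consequently,
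$$\mathbb E\big[Q;\ \gamma_{0,x}\subset{\rm B}(n^2)\big]=\sum_{\gamma\subset{\rm B}(n^2)}\sum_j\mathbb P\big(X\in K_{\le j}\times K_{>j}\big)\le|{\rm B}(n^2)|.$$
Since $\gamma_{0,x}\subset{\rm B}(n^2)$ w.o.p., Markov's inequality proves the claim.

#### 3.3.2. Iteration over scales

Fix $K$ satisfying (3.7) and (3.9). From now on, all randomness comes from $\nu$. Put
$$\pi(J)=\nu(G_J=0).$$
For $J'\subset J$ we have $\{G_J=0\}\subset\{G_{J'}=0\}$.

Given an interval $J$, sample $X$ from $\nu$. Obtain $Y$ by resampling the coordinates in $J$ from their conditional law given $X_{J^c}$. Set
$$U_j=\sum_{i\le j}(X_i-Y_i),\qquad\sigma(J)^2=\max_j\mathbb EU_j^2 .$$
The next two lemmas are the observations (O1) and (O2).

**Lemma 3.5.** *For every interval $J$ and integer $H\ge1$,*
$$\nu(G_J<H)\le\frac{CH\log n}{\sigma(J)}.$$

Let $r\ge64$ be even. Let $B$ be an interval divided into $r$ consecutive *children* $B_1,\dots,B_r$ of equal length at least $\ell_0$. Put
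$$\rho(B)=\frac1r\sum_{i=1}^r\pi(B_i)-\pi(B)\ge0 .$$
Let $\chi_B$ equal $-1$ on the first half of $B$, $1$ on the second half, and $0$ elsewhere. Define
$$Z_B(X)=\frac1{|B|}\sum_j\chi_B(j)\sum_{i\le j}X_i=\sum_{i\in B}a_iX_i .$$
The coefficients $a_i$ form a tent of height $1/2$ over $B$.

**Lemma 3.6.** *We have $\mathbb E\operatorname{Var}(Z_B\mid X_{B^c})\ge c\,\big(\rho(B)+r^{-1/2}\big)^{-2}$, where $c$ depends only on $\delta$.*

We prove both lemmas in Section 3.4, after completing the proof of the proposition.

Suppose that $J$ can be subdivided $q$ times in this way. Let $\mathcal B$ consist of its descendants of depths $0,\dots,q-1$, and let $\bar\pi$ be the average of $\pi$ over those of depth $q$. Then
$$\sum_{B\in\mathcal B}\frac{|B|}{|J|}=q,\qquad\sum_{B\in\mathcal B}\frac{|B|}{|J|}\rho(B)=\bar\pi-\pi(J)\le\bar\pi .$$

The functions $\chi_B$, $B\in\mathcal B$, are orthogonal. Moreover,
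$$\mathbb E\big(Z_B(X)-Z_B(Y)\big)^2=2\,\mathbb E\operatorname{Var}(Z_B\mid X_{J^c})\ge2\,\mathbb E\operatorname{Var}(Z_B\mid X_{B^c}).$$
By Bessel's inequality, Lemma 3.6 and Jensen's inequality,
$$\sigma(J)^2\ge\frac1{|J|}\sum_{j\in J}\mathbb EU_j^2\ge c\sum_{B\in\mathcal B}\frac{|B|}{|J|}\big(\rho(B)+r^{-1/2}\big)^{-2}\ge\frac{c\,q^3}{(\bar\pi+qr^{-1/2})^2}.$$
Lemma 3.5 then gives, for a constant $C_1\ge1$,
$$\nu(G_J<H)\le C_1H\,q^{-3/2}(\log n)\,\big(\bar\pi+qr^{-1/2}\big).\tag{3.10}$$

Choose
$$q=\lceil(2C_1\log n)^{2/3}\rceil,\qquad p=\lceil2(\log n)^{1/7}\rceil,\qquad r=4^p,\qquad L=\ell_0r^{pq}.$$
Then $(\log n)^{2/3}\le\log L\le C(\log n)^{20/21}$.

Let $\pi_j$ be the maximum of $\pi$ over intervals of length $\ell_0r^{jq}$. With $H=1$, (3.10) gives $\pi_j\le\frac12(\pi_{j-1}+q2^{-p})$. Since $\pi_0\le1$, it follows that $\pi_j\le2^{-j}+q2^{-p}$. One more application of (3.10) yields
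$$\nu(G_J<H)\le H(q+1)2^{-p}\qquad\text{whenever }|J|=L.$$

Take $H=\lfloor u/\eta\rfloor+1\le Cu\Lambda^{3d}$. By (3.8) and (3.9), the probability in Proposition 3.2 is at most
$$Cn^{-2}+Cu\Lambda^{3d}(q+1)2^{-p}\le u\,\varepsilon_n.\qquad∎$$

### 3.4. Proof of Lemmas 3.5 and 3.6

#### 3.4.1. Proof of Lemma 3.5

We first show that the nonincreasing sequence $\nu(G_J\ge k)$, $k\ge0$, is log-concave. In terms of the partial sums $S_j=X_1+\dots+X_j$, with $S_0=0$, the set $K\cap\{G_J\ge k\}$ is defined by
$$0\le S_j-S_{j-1}\le1,\qquad S_j-S_i\le D_{(i,j]}-k\,\mathbf 1\{(i,j]\supset J\}.$$
The average of a solution for $k-1$ and a solution for $k+1$ satisfies the inequalities for $k$. An integer bound on a difference of two coordinates is preserved when all coordinates are rounded down, or all are rounded up. Lemma 2.4, applied to indicator functions, gives the log-concavity. Hence
$$\nu(G_J\ge H)\ge\nu(G_J\ge H_0)^{H/H_0}\qquad\text{for integers }1\le H\le H_0.\tag{3.11}$$

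Write $\sigma=\sigma(J)$. We may assume that $\sigma\ge2H$, since otherwise the lemma is trivial. Put $H_0=\lceil\sigma/2\rceil$. Each $U_j$ is symmetric, integer-valued and bounded by $l$, and one of them has second moment $\sigma^2\ge4$. Therefore the event $\mathcal E=\{\min_jU_j\le-H_0\}$ has probability at least $l^{-2}$.

On $\mathcal E$, let $k$ be the first minimizer of $U$. It lies in $J$. Exchange the two samples after $k$:
$$W=(X_{\le k},Y_{>k}),\qquad W'=(Y_{\le k},X_{>k}).$$
A constraint lying on one side of $k$ holds for $W$, because it holds for both $X$ and $Y$. For $I=(i,j]$ with $i\le k\le j$,
$$W(I)=Y(I)+U_k-U_i\le Y(I)\le D_I.$$
If $I\supset J$, then $U_i=0$ and $W(I)\le D_I-H_0$. Thus $W\in K$ and $G_J(W)\ge H_0$. Also, $W'\in K_{\le k}\times K_{>k}$.

Let $\xi=X_{J^c}$, and use a subscript $\xi$ for the elements of a set which agree with $\xi$ outside $J$. Both $W$ and $W'$ agree with $\xi$, and $(k,W,W')$ determines $(X,Y)$. Counting pairs gives
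$$\mathbb P(\mathcal E\mid\xi)\le\nu(G_J\ge H_0\mid\xi)\,Q_\xi,\qquad Q_\xi=\frac1{|K_\xi|}\sum_k\big|(K_{\le k}\times K_{>k})_\xi\big|.$$

We have $\mathbb EQ_\xi\le Q$. Since a probability is at most its square root, the Cauchy–Schwarz inequality gives
$$l^{-2}\le\mathbb P(\mathcal E)\le\big(Q\,\nu(G_J\ge H_0)\big)^{1/2}.$$
By (3.11) and (3.9),
$$\nu(G_J<H)\le1-(l^4Q)^{-H/H_0}\le\frac{2H\log(l^4Q)}\sigma\le\frac{CH\log n}\sigma.\qquad∎$$

#### 3.4.2. Proof of Lemma 3.6

Write $Z=Z_B$, $\rho=\rho(B)$ and $r'=r/2-1\ge r/4$. For $1\le i\le r'$, mark one index $e_i\in B_{2i}$, to be chosen below.

Call $e_i$ *free* if placing a $1$ there respects all constraints that contain no other marked index. This depends only on the unmarked bits, and a marked index which is not free has bit $0$. Let $\mathcal G$ be generated by the unmarked bits and the sum of the marked bits.

Sample $X$ from $\nu$, and independently choose $(i,j)$ uniformly in $\{1,\dots,r'\}^2$. If $e_i$ and $e_j$ are free, propose to exchange their bits. Reject the proposal if the result is not in $K$. Let $X'$ be the outcome. For each $(i,j)$ this operation is an involution of $K$ which preserves the variables generating $\mathcal G$. So $(X,X')$ is exchangeable given $\mathcal G$.

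*Size of a move.* If an element of $K$ has ones at both $e_i$ and $e_j$, then lowering either one gives two elements of $K$ related by an accepted move. Hence
$$\mathbb E\big(Z(X')-Z(X)\big)^2\ge\frac1{r'^2}\sum_{i,j}(a_{e_i}-a_{e_j})^2\,\nu(X_{e_i}=X_{e_j}=1).$$
For a fixed positive fraction of the pairs, $|a_{e_i}-a_{e_j}|\ge1/8$ whatever the marks are. For $i\ne j$, the average of $\nu(X_{e_i}=X_{e_j}=1)$ over all choices of marks is at least $\delta^2/2$, by (3.9). We can therefore fix the marks so that
$$\mathbb E\big(Z(X')-Z(X)\big)^2\ge\kappa,\tag{3.12}$$
where $\kappa>0$ depends only on $\delta$.

*Rejections.* Suppose that a proposal raising $e_i$ and lowering $e_j$ is rejected. Let $X^0\in K$ be obtained from $X$ by only lowering $e_j$. Then $G_B(X^0)\ge1$.

The violated constraint contains $e_i$ and is tight at $X^0$. Since $e_i$ is free, this constraint contains another marked index, and so it contains $B_{2i-1}$ or $B_{2i+1}$. Thus one of these two children has gap $0$ at $X^0$.

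For fixed $i,j$, the map $X\mapsto X^0$ is injective on this event. Its probability is therefore at most $\pi(B_{2i-1})+\pi(B_{2i+1})-2\pi(B)$. Averaging over pairs and allowing both orientations,
$$\mathbb P(\text{rejection})\le\frac{4r}{r'}\,\rho\le16\rho.\tag{3.13}$$

*Drift.* The proposed change of $Z$ is
$$D=(a_{e_i}-a_{e_j})(X_{e_j}-X_{e_i})\,\mathbf 1\{e_i,e_j\text{ are free}\},$$
and $|D|\le1$. Let $f\le r'$ be the number of free indices. Summing over $i,j$ gives
$$\mathbb E[D\mid X]=\beta-\frac{2f}{r'^2}\,Z(X),\tag{3.14}$$
where $\beta$ and $f$ are $\mathcal G$-measurable.

Let $\hat X$ be a copy of $X$ given $\mathcal G$, conditionally independent of $(X,i,j)$. Put
$$V=Z(X)-Z(\hat X),\qquad V'=Z(X')-Z(\hat X),\qquad v=\mathbb EV^2=2\,\mathbb E\operatorname{Var}(Z\mid\mathcal G).$$
For $s\ge2$, let $\phi(y)=\max(-s,\min(y,s))$. By (3.12) and Chebyshev's inequality,
$$\mathbb E\big[(\phi(V')-\phi(V))(V'-V)\big]\ge\kappa-\mathbb P(|V|>s-1)\ge\kappa-\frac{4v}{s^2}.$$

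By exchangeability, the left side equals $-2\,\mathbb E[\phi(V)(V'-V)]$. Here $V'-V=D-D\,\mathbf 1\{\text{rejection}\}$. The symmetry between $X$ and $\hat X$ gives
$$\mathbb E[\phi(V)\mid\mathcal G]=0,\qquad\mathbb E[\phi(V)Z(X)\mid\mathcal G]=\tfrac12\mathbb E[\phi(V)V\mid\mathcal G]\le\tfrac12\mathbb E[V^2\mid\mathcal G].$$
Together with (3.13) and (3.14), this yields
$$\kappa\le v\Big(\frac4{s^2}+\frac8r\Big)+32s\rho .$$

Put $\rho'=\rho+r^{-1/2}$. If $\rho'\le\kappa/128$, take $s=\kappa/(64\rho')$ to obtain $v\ge c/\rho'^2$. Otherwise, (3.12) and $\mathbb E(Z(X')-Z(X))^2\le2v$ give $v\ge\kappa/2\ge c/\rho'^2$. Since $X_{B^c}$ is $\mathcal G$-measurable, $\mathbb E\operatorname{Var}(Z\mid X_{B^c})\ge v/2$. ∎

## 4. Proof of Proposition 1.2

Put $D(u,v)=T(u,v)-\mu(v-u)$ and $a(x)=m(x)-\mu(x)$. We must bound $\mathbb E|\Xi|$, where
$$\Xi=D(0,x+y)-D(0,x).$$

Let $\varepsilon'>0$. By Theorem 1.1(i), $a$ changes by at most $\varepsilon'$ across all but finitely many edges. Summing along a shortest lattice path gives the first bound below, and Lemmas 2.1(a) and 2.2 give the second. For all $u,v$,
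$$|a(u)-a(v)|\le\varepsilon'|u-v|+C_{\varepsilon'},\qquad\mathbb E|D(u,v)|\le\varepsilon'|u-v|+C_{\varepsilon'}.\tag{4.1}$$

By Theorem 1.1(ii) and homogeneity, there is $k\ge1$ such that
$$\mu(w+y)-\mu(w)\le\nabla\mu(w)\cdot y+\varepsilon|y|\qquad\text{whenever }|w|\ge k|y|>0 .\tag{4.2}$$
Take $\varepsilon'=\varepsilon/k$, and assume that $y\ne0$. If $|x|\le k|y|$, then (4.1) gives $\mathbb E|\Xi|\le C\varepsilon|y|+C_\varepsilon$.

Otherwise, let $u$ be a lattice point within distance $d$ of $w=k|y|x/|x|$. Set
$$V=T(0,x-u)+T(x-u,x)-T(0,x)\ge0 .$$
Since $\mu(x-u)+\mu(u)-\mu(x)\le C$, (4.1) gives $\mathbb EV\le C\varepsilon|y|+C_\varepsilon$. By the triangle inequality,
$$T(0,x+y)-T(0,x)\le V+T(x-u,x+y)-T(x-u,x).$$
By (4.2), convexity and $\nabla\mu(w)=\nabla\mu(x)$,
$$\mu(u+y)-\mu(u)\le\mu(x+y)-\mu(x)+\varepsilon|y|+C.$$
Therefore
$$\Xi\le V+|D(x-u,x+y)|+|D(x-u,x)|+\varepsilon|y|+C,$$
and $\mathbb E\,\Xi_+\le C\varepsilon|y|+C_\varepsilon$.

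Finally, $\mathbb E|\Xi|=2\,\mathbb E\,\Xi_+-\big(a(x+y)-a(x)\big)$. Using (4.1) once more and renaming $\varepsilon$ completes the proof. ∎
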